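\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\IK{{\mathbb K}}
\def\IC{{\mathbb C}}
\def\mD{\mathcal{D}}
\def\mX{\mathcal{X}}
\def\zbar{{\overline z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{A heat flow for Teichm\"uller's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study a gradient flow of Ahlfors' energy $\int_R\IK^p\,d\sigma$ on the diffeomorphisms between two closed Riemann surfaces. The flow is a quasilinear parabolic system. We prove that it never becomes singular and never leaves the diffeomorphisms, whatever the initial map. For fixed $p>1$ it converges smoothly and exponentially fast to the $L^p$-extremal mapping. When the exponent grows linearly in time it converges to the Teichm\"uller mapping, and the maximal dilatation at time $t$ exceeds its least possible value by $O(1/t)$. The existence of these extremal mappings is not assumed; it follows from the flow.
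\end{abstract}

\section{Introduction}
\subsection{Teichm\"uller's theorem and the search for a flow.}
Let $f_0:R\to S$ be an orientation preserving diffeomorphism between closed Riemann surfaces. Write $K(f)$ for the maximal dilatation of a mapping, and $K_*$ for its infimum over the homotopy class of $f_0$. If $K_*>1$, Teichm\"uller's theorem \cite{T} says that the infimum is attained by a mapping with Beltrami coefficient $k\overline\psi/|\psi|$, where $\psi$ is a holomorphic quadratic differential. Ahlfors \cite{Ah} approached this mapping by minimising
\[
\mathsf E_p(f)=\int_R\IK^p(z,f)\,d\sigma,\qquad \IK=\frac{1+|\mu_f|^2}{1-|\mu_f|^2},
\]
and letting $p\to\infty$. Martin and Yao have recently shown that the minimisers are unique diffeomorphisms \cite{MY1}, and that the problem is dual to that of Gerstenhaber and Rauch \cite{MY2}; for the latter see also \cite{Me}.

For harmonic mappings there is more than a minimiser. The heat flow of Eells and Sampson \cite{ES} carries every mapping to it. It is natural to ask for the same in Teichm\"uller's theory: a local evolution equation which improves an arbitrary diffeomorphism until it is extremal.

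The harmonic map flow does not preserve diffeomorphisms. Capogna and Raich \cite{CR} proposed a gradient flow of mean distortion, in all dimensions, and proved short time existence. Global flows of surface diffeomorphisms have been found by Wang \cite{W}, who deforms area preserving maps to minimal Lagrangian ones, and by Andrews and Carapetis \cite{AC}, who deform diffeomorphisms of flat tori to affine ones. Lui, Gu and Yau \cite{LGY} study a nonlocal iteration for Teichm\"uller mappings based on harmonic energy. We know of no earlier parabolic equation proved to converge to them.

Fix a smooth conformal metric $\sigma$ of area one on $R$, and put
\[
A=\frac{Df^TDf}{J(z,f)},\qquad \IK=\tfrac12\tr A,\qquad N=\frac A\IK-I .
\]
No metric on $S$ is involved. The flow of this article is
\begin{equation}\label{flow}
\partial_tf=Df\,V,\qquad V=\dv N+(pN-I)\nabla\log\IK .
\end{equation}
It is the gradient flow of $\mathsf E_p$ for a weighted $L^2$ metric, different from the metric of \cite{CR}. We allow $p$ to depend on time, so that Ahlfors' two steps are taken together. Our main result is the following.

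\begin{theorem}\label{main}
Suppose $K_*>1$, and let $p(t)=p_0+t$ with $p_0\geq2$. Then (\ref{flow}) has a unique smooth solution $f_t$, $0\le t<\infty$, starting at $f_0$, and every $f_t$ is a diffeomorphism. As $t\to\infty$, $f_t$ converges uniformly (modulo translations, if $S$ is a torus) to a Teichm\"uller mapping $f_\infty$, with $\mu_{f_\infty}=k\overline\psi/|\psi|$ and $K(f_\infty)=K_*$. Moreover
\[
K(f_t)\leq K_*+\frac Ct,\qquad \int_R|\mu_{f_t}-\mu_{f_\infty}|^2\,|\psi|\leq\frac Ct .
\]
At all times $\max\IK(\cdot,f_t)\leq e^{C_0/p_0}\max\IK(\cdot,f_0)$, where $C_0$ depends only on $(R,\sigma)$ and $K_*$.
\end{theorem}

Thus the limit is reached along a smooth isotopy, although the limit itself is not smooth in genus two and higher. Punctured surfaces are treated in \S5.4.

\subsection{Long time existence.}
The analytic core of Theorem \ref{main} is that the flow has no singularities. Let $\kappa$ be the Gauss curvature of $\sigma$, and $\kappa_0=\min\kappa$.

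\begin{theorem}\label{global}
Let $p(t)=p_0$ or $p(t)=p_0+t$, with $p_0\geq1$. For every $f_0$, equation (\ref{flow}) has a unique smooth solution through diffeomorphisms for all $t\geq0$, and
\begin{equation}\label{dil}
K(f_t)-\frac1{K(f_t)}\leq e^{-2\kappa_0t}\Big(K(f_0)-\frac1{K(f_0)}\Big).
\end{equation}
\end{theorem}

\subsection{The regime of fixed exponent.}
\begin{theorem}\label{fixed}
Let $p>1$ be constant. Then $f_t$ converges exponentially fast, in every $C^k$ norm, to a diffeomorphism which minimises $\mathsf E_p$ among the quasiconformal mappings homotopic to $f_0$. Any two such minimisers differ by a conformal automorphism of $S$.
\end{theorem}

For hyperbolic $\sigma$ the limit is therefore the minimiser of \cite{MY1}. Theorem \ref{fixed} also covers the case $K_*=1$, in which the limit is conformal. A further consequence is a form of the theorems of Smale \cite{Sm} and Earle--Eells \cite{EE} with control of the dilatation.

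\begin{corollary}\label{retract}
For constant $p>1$ the flow, on $0\le t\le\infty$, is a strong deformation retraction of the diffeomorphisms in a homotopy class onto the minimisers of $\mathsf E_p$. If $\kappa\geq0$, it does not increase $K(f)$.
\end{corollary}

Our results concern smooth initial data on surfaces without boundary. We do not prove convergence for $p=1$.

\subsection{Addressing the lack of a regularity theory.}
Equation (\ref{flow}) is a system, and the scalar H\"older estimates do not apply to it. The conformal factor of $Df$ has no a priori bound either. Three facts make up for this.
\begin{itemize}
\item The distortion satisfies a scalar parabolic inequality containing the term $-|\nabla N|^2$. This bounds $\IK$, and shows that near any point the solution is almost affine at some scale.
\item The polyconvexity of $\IK^p$ gives a Caccioppoli inequality, which carries this flatness to all smaller scales.
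\item For large $p$, a small velocity forces the normalised tensor $\IK^pN$ to be almost holomorphic on the fixed surface $R$. This gives convergence and its rate.
\end{itemize}
Finding a good scale from a subsolution and a Green function is an idea from the theory of harmonic maps \cite{GH}. The blow-up argument follows the pattern of Evans \cite{Ev}. Gradient flows of diffeomorphisms with the velocity measured in this Eulerian way appear in \cite{ESG}. The ellipticity of the inner variational equation on $R$ is the basis of the estimates for minimisers in \cite{MY0,MY1,MY2}. The comparison in \S4 adapts arguments of \cite{CH,MM}; compare also \cite{MY2}.

\subsection{Notation and quoted results.}
Write $e^{\pm s}$, $s\geq0$, for the eigenvalues of $A$. Then $\IK=\cosh s$ and $K(f)=\max e^s$. For trace-free symmetric endomorphisms we use $\langle X,Y\rangle=\frac12\tr XY$, so that $X^2=|X|^2I$. Other matrices carry the Hilbert--Schmidt norm. We put
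\[
u=\log\IK,\qquad \nu=|N|^2=\tanh^2s=1-e^{-2u}.
\]
Trace-free symmetric tensors are the real parts of quadratic differentials, and the holomorphic ones are those with $\dv X=0$. In a coordinate with $\sigma=\varrho|dz|^2$, the tensor $N$ corresponds to $2\varrho\,\overline{\mu_f}\,dz^2/(1+|\mu_f|^2)$.

From Teichm\"uller theory we need only the length--area inequality of Reich and Strebel \cite{RS,Ga}, which on a torus is Gr\"otzsch's. Let $\phi$ be a holomorphic quadratic differential on a closed surface and $e$ its unit horizontal direction. If $h$ is a quasiconformal self-map homotopic to the identity, then
\begin{equation}\label{RS}
\int|\phi|\leq\int|\phi|\,\frac{|Dh\,e|^2}{J(z,h)} .
\end{equation}
We use the standard facts on quasiconformal mappings in \cite{AIM}. These include compactness, and the fact that an almost everywhere limit of Beltrami coefficients is the coefficient of the limit mapping. They also include the estimate
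\begin{equation}\label{Bel}
\|DG\|_{L^2(B')}\leq C\big(\|G\|_{L^2(B)}+\|G_\zbar-\mu G_z\|_{L^2(B)}\big),
\end{equation}
valid for discs $B'\Subset B$ and $|\mu|\leq k<1$.

From linear parabolic theory we use Schauder estimates for systems \cite{Ei}, and the following two results on $\partial_t-\dv(a\nabla\,\cdot\,)$, where $a$ is symmetric and $L^{-1}\leq a\leq L$.
\begin{itemize}
\item[(M)] (Moser; see \cite[Ch.~VI]{Li}.) If $\omega\geq0$ and $\partial_t\omega\leq\dv(a\nabla \omega)+L\omega$ weakly on $R\times[0,1]$, then $\max \omega(\cdot,1)^\gamma\leq C\int_0^1\!\int_R\omega^\gamma$ for every $\gamma>0$, with $C=C(R,\sigma,L,\gamma)$.
\item[(A)] (Aronson \cite{Ar}.) The Dirichlet Green function of a plane disc centred at $x_0$ satisfies $\Gamma(x_0,t_0;x,t_0-\tau)\geq c/\tau$ for $|x-x_0|^2\leq b\tau$ and $0<\tau\leq\tau_b$. Here $b>0$ is arbitrary, and $c,\tau_b>0$ depend only on $b$, $L$ and the radius.
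\end{itemize}

\section{Equations for the flow}
\subsection{The first variation and parabolicity.}
If $\partial_tf=Df\,X$, the pulled back conformal structure changes by its Lie derivative along $X$. That is,
\[
\partial_tA=\nabla_XA+A\nabla X+(\nabla X)^TA-(\dv X)A .
\]
Taking traces gives
\begin{equation}\label{var}
\partial_tu=X\cdot\nabla u+\tr(N\nabla X).
\end{equation}
The field $V$ in (\ref{flow}) satisfies
\begin{equation}\label{divT}
\IK^pV=\dv T,\qquad T=\IK^p\big(N-\tfrac1pI\big).
\end{equation}
For constant $p$, integration by parts now gives
\begin{equation}\label{grad}
\frac d{dt}\mathsf E_p(f)=-p\int_R\IK^p\,V\cdot X\,d\sigma .
\end{equation}
So (\ref{flow}) is the gradient flow for the metric $p\int\IK^p|X|^2d\sigma$, and $V=0$ is the inner variational equation.

For a matrix $F$ with positive determinant, put $\IK(F)=|F|^2/(2\det F)$ and $W(F)=\IK(F)^p/p$. Then $F^TW'(F)=\IK^pN$ and $T=F^TW'(F)-WI$. In conformal coordinates, with Euclidean operators,
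\begin{equation}\label{local}
\begin{aligned}
V&=\varrho^{-1}\big(\IK^{-p}\dv T(Df)+N\nabla\log\varrho\big),\\
\dv T(Df)&=Df^T\dv W'(Df).
\end{aligned}
\end{equation}

\begin{lemma}\label{convex}
Let $W(F|F_0)=W(F)-W(F_0)-W'(F_0):(F-F_0)$. Then
\[
W(F|F_0)\geq\frac{\IK(F_0)^{p-1}}{4\IK(F)|F_0|^2}\,|F-F_0|^2-\frac{\IK(F_0)^p}{\det F_0}\det(F-F_0).
\]
\end{lemma}
\pf By convexity of $t^p/p$ it suffices to take $p=1$. Expanding both sides shows that
\[
W(F|F_0)+\frac{\IK(F_0)}{\det F_0}\det(F-F_0)=\frac{\det F}2\,|F^{-1}-F_0^{-1}|^2 .
\]
Now use $|F-F_0|\leq|F|\,|F^{-1}-F_0^{-1}|\,|F_0|$.\eop

Taking $F-F_0$ of rank one shows that $W''$ is positive on rank one matrices. By (\ref{local}), the principal symbol of (\ref{flow}) is then a product of two positive definite matrices. So the system is parabolic in Petrovskii's sense. It has a unique smooth solution for a short time, depending continuously on $f_0$; see \cite{Ei} or \cite[Ch.~15]{Ta}.

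If $\Phi_t$ is the flow of $-V$, then
\begin{equation}\label{transport}
f_t\circ\Phi_t=f_0 .
\end{equation}
We shall also need the equation for $\mu=\mu_f$. Writing $V$ as a complex number $v$, and $\xi=v+\mu\overline v$, we have $\partial_tf=\xi f_z$. Hence
\begin{equation}\label{mu}
\partial_t\mu=\xi_\zbar-(\mu\xi)_z+2\mu_z\xi .
\end{equation}

\subsection{The equation for the distortion.}
\begin{lemma}\label{evol}
Let $a=(1+(p-1)\nu)I-N$. Along the flow,
\begin{equation}\label{ueq}
\begin{aligned}
\partial_tu={}&\dv(a\nabla u)-|\nabla N|^2-2\kappa\nu\\
&+\dv N\cdot(2I-pN)\nabla u+\nabla u\cdot(pN-I)\nabla u .
\end{aligned}
\end{equation}
\end{lemma}
\pf We apply (\ref{var}) with $X=\dv N+Y$, where $Y=(pN-I)\nabla u$. By the Weitzenb\"ock formula for quadratic differentials, the trace-free symmetric part of $\nabla\dv N$ is $\frac12(\Delta N-2\kappa N)$. Therefore
\[
\tr(N\nabla\dv N)=\tfrac12\Delta\nu-|\nabla N|^2-2\kappa\nu ,
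\]
and $\frac12\nabla\nu=(1-\nu)\nabla u$. Since $N^2=\nu I$,
\[
\tr(N\nabla Y)=\dv\big((p\nu I-N)\nabla u\big)-Y\cdot\dv N .
\]
Adding these and $X\cdot\nabla u=\dv N\cdot\nabla u+Y\cdot\nabla u$ gives (\ref{ueq}).\eop

The eigenvalues of $a$ are $1+(p-1)\nu\pm\sqrt\nu$, which are positive. At a spatial maximum of $u$ we therefore have $\partial_tu\leq-2\kappa_0\nu$. Because $\sinh^2s=e^{2u}-1=\nu e^{2u}$, this proves (\ref{dil}) for as long as the solution exists. It also shows that $U(t)=\max u(\cdot,t)$ satisfies
\begin{equation}\label{Ulin}
U(t)\leq U(0)+2|\kappa_0|t .
\end{equation}
Using $|\dv N|\leq\sqrt2\,|\nabla N|$ in (\ref{ueq}) we find
\[
\partial_tu\leq\dv(a\nabla u)-\tfrac12|\nabla N|^2+10p^2|\nabla u|^2+2|\kappa_0| .
\]
Consequently, wherever $\Lambda a\geq10p^2$, the function $\omega=e^{\Lambda u}$ satisfies
\begin{equation}\label{sub}
\partial_t\omega\leq\dv(a\nabla \omega)-\tfrac12\Lambda \omega|\nabla N|^2+2|\kappa_0|\Lambda \omega .
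\end{equation}

\section{Proof of Theorem \ref{global}}
We shall prove the following estimate.

\begin{proposition}\label{reg}
Let $f$ be a smooth solution on $R\times[0,t^+)$ with $\IK\leq M$ and $p\leq M$. For every $k$ and $t_*>0$, we have $|\nabla^kN|\leq C$ on $R\times[t_*,t^+)$, where $C=C(R,\sigma,M,k,t_*)$.
\end{proposition}

This implies Theorem \ref{global}. Indeed, if the maximal time $t^+$ were finite, then (\ref{Ulin}) and the proposition would bound $V$ in every $C^k$. By (\ref{transport}), $f_t$ would converge smoothly to a diffeomorphism as $t\to t^+$, and the solution could be continued.

In the rest of this section, constants depend only on $R,\sigma,M$ and $t_*$.

\subsection{Local formulation.}
Fix finitely many conformal charts such that each point of $R$ lies well inside one of them. Given $(x_0,t_0)$ with $t_0\geq t_*$, put $Q_r=B_r(x_0)\times(t_0-r^2,t_0]$.

On a chart, lift $f$ to the universal cover of $S$, regarded as a subdomain of $\widehat\IC$. Each $f_t$ becomes a quasiconformal embedding into $\widehat\IC$. We may compose $f$ with any fixed M\"obius transformation, as this changes neither $N$ nor the equation. When $f$ is finite on $\overline{Q_r}$, let $F_r$ be the mean of $Df$ over $Q_r$. The excess is
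\[
\mX(r)=r+\frac1{|F_r|^2|Q_r|}\iint_{Q_r}|Df-F_r|^2 ,
\]
taken to be infinite if $F_r=0$.

Rescale $Q_r$ parabolically to the unit cylinder $Q_1=B_1\times(-1,0]$, and freeze the exponent in $W$ and $T$ at $p=p(t_0)$. By (\ref{local}), the rescaled map satisfies
\begin{equation}\label{resc}
\partial_tf=Df\,V,\qquad V=m\dv T(Df)+E,\qquad |E|\leq Cr(1+|\nabla N|).
\end{equation}
Here $m=\varrho(x_0)^{-1}\IK^{-p}$ is bounded above and below.

Since $\IK\le M$, the matrix $a$ is uniformly elliptic, and (\ref{sub}) holds everywhere for a fixed $\Lambda$. The function $\omega$ is then bounded, with $|\nabla \omega|\leq C|\nabla N|$ and
\begin{equation}\label{sub2}
\partial_t\omega\leq\dv(a\nabla \omega)-c|\nabla N|^2+C .
\end{equation}
Multiply by the square of a cutoff function for $B_r\subset B_{2r}$ and integrate. Before rescaling, this gives
\begin{equation}\label{morrey}
\iint_{Q_r}|\nabla N|^2\leq Cr^2 .
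\end{equation}
After rescaling it gives
\begin{equation}\label{apriori}
\|\nabla N\|_{L^2(Q_1)}+\|V\|_{L^2(Q_1)}\leq C,\qquad \|E\|_{L^2(Q_1)}\leq Cr .
\end{equation}

\subsection{Existence of an almost affine scale.}
\begin{lemma}\label{flat}
For each $\epsilon>0$ there is $r_\epsilon>0$ with the following property. At every $(x_0,t_0)$, after a M\"obius change of $f$, we have $\mX(r)\leq\epsilon$ for some $r\geq r_\epsilon$.
\end{lemma}
\pf Fix $j\geq2$ and a small $\tau_j>0$. By (\ref{sub2}), the function
\[
\sup \omega-\omega+C(t-t_0+\tau_j)
\]
is a bounded nonnegative supersolution on $[t_0-\tau_j,t_0]$, with source at least $c|\nabla N|^2$. Its value at $(x_0,t_0)$ therefore dominates the Green potential of that source. Applying (A) in area preserving coordinates, we obtain
\[
\int_0^{\tau_j}\frac1\tau\int_{|x-x_0|^2\leq j^3\tau}|\nabla N|^2(x,t_0-\tau)\,dx\,d\tau\leq C_j .
\]
Among sufficiently many disjoint intervals $(r^2/j,r^2)$, one contributes at most $1/j$ to this integral. So there is $r_j^*>0$, independent of the point and the solution, and a radius $r\in[r_j^*,1/j]$ with
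\begin{equation}\label{small}
\frac1{r^2}\int_{t_0-r^2}^{t_0-r^2/j}\int_{B_{jr}}|\nabla N|^2\leq\frac1j .
\end{equation}
It suffices to prove that, for any sequence of points and solutions, the excess at these radii tends to $0$ along a subsequence, after M\"obius changes.

Rescale to get maps $f_j$ on $B_j\times[-1,0]$. We use (\ref{small}) for $t\leq-1/j$, and (\ref{morrey}) with Cauchy--Schwarz for $t\geq-1/j$. For every $\rho$ this gives
\begin{equation}\label{L1L2}
\int_{-1}^0\big(\|\nabla N_j\|_{L^2(B_\rho)}+\|V_j\|_{L^2(B_\rho)}\big)\,dt\to0 .
\end{equation}

Normalise $f_j(\cdot,-1)$ to fix three points. A subsequence converges locally uniformly to a quasiconformal embedding $f_*$ of $\IC$. It omits one point, which we move to $\infty$.

Each $f_j(\cdot,t)$ is injective, so its Dirichlet energy for the spherical metric is at most $8\pi M$. Hence (\ref{L1L2}) and $\partial_tf_j=Df_j\,V_j$ show that $f_j(\cdot,t)\to f_*$ locally in measure, uniformly in $t$. By the compactness of quasiconformal embeddings, the convergence is locally uniform, again uniformly in $t$.

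Pass to a subsequence for which $\nabla N_j(\cdot,t)\to0$ in $L^2_{loc}$ for almost every $t$. For such $t$, every subsequence of $\mu_j(\cdot,t)$ has a further subsequence converging almost everywhere to a constant. That constant must be $\mu_{f_*}$. Thus $f_*$ is affine, and $\mu_j\to\mu_{f_*}$ in $L^2(B_2\times(-1,0))$. Applying (\ref{Bel}) to $f_j-f_*$ gives $Df_j\to Df_*$ in $L^2(Q_1)$. So the excess tends to $0$.\eop

\subsection{A Caccioppoli inequality.}
Suppose $\mX(r)=\epsilon^2$ is small. Rescale as in (\ref{resc}), and multiply $f$ by a constant so that the mean $F_0$ of $Df$ over $Q_1$ has norm one. Then $F_0$ is close to the cone $\{|F|^2\leq2M\det F\}$, so $\IK(F_0)\leq2M$.

The functions $W$, $N$, $T$ and $F^TW'(F)$ are bounded on this cone and smooth near $F_0$. Hence, for $F$ in the cone,
\begin{equation}\label{taylor}
\begin{gathered}
|W(F|F_0)|+|T(F)-T(F_0)-T'(F_0)(F-F_0)|\leq C|F-F_0|^2,\\
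|F^T(W'(F)-W'(F_0))|+|T(F)-T(F_0)|+|N(F)-N(F_0)|\leq C|F-F_0| .
\end{gathered}
\end{equation}

\begin{lemma}\label{cacc}
In this situation $\|\nabla N\|_{L^2(Q_{1/2})}+\|V\|_{L^2(Q_{1/2})}\leq C\epsilon$.
\end{lemma}
\pf Let $\eta=\zeta^2$, where $\zeta\in C_0^\infty(B_{3/4})$ equals $1$ on $B_{1/2}$. Then $|\nabla\eta|^2\leq C\eta$. Put $G=f-F_0x-c(t)$, with $c(t)$ chosen so that $\int\eta\,G=0$. Poincar\'e's inequality gives $\|G\|_{L^2(B_1)}\leq C\|DG\|_{L^2(B_1)}$ at each time. Choose $t_1\in(-1,-\frac14)$ with $\|DG(t_1)\|_{L^2(B_1)}\leq C\epsilon$.

We first claim that $|G|\leq C$ on $B_{3/4}\times(-1,0]$. By (\ref{apriori}),
\[
\iint_{Q_1}|\partial_tf|\leq\|Df\|_{L^2(Q_1)}\|V\|_{L^2(Q_1)}\leq C .
\]
Comparing with time $t_1$, we see that $f-c(t)$ is bounded in $L^1(B_1)$ for all $t$. The components of a quasiconformal map solve a uniformly elliptic equation in divergence form. So $f-c(t)$ is bounded on $B_{3/4}$, which proves the claim.

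Now consider
\[
H(t)=\int\eta^2\,W(Df|F_0)+\lambda\int\eta\,|G|^2 .
\]
Integration by parts gives $|\int\eta^2\det DG|\leq C\int\eta|\nabla\eta||G||DG|$. By Lemma \ref{convex} we can therefore fix $\lambda$ so large that $H\geq0$ at all times. By (\ref{taylor}), $H(t_1)\leq C\epsilon^2$.

We differentiate the two terms of $H$. By (\ref{local}) and (\ref{taylor}),
\[
\frac d{dt}\int\eta^2\,W(Df|F_0)\leq-\int\eta^2\,V\cdot\dv T+C\int\eta\,|V||DG| .
\]
Since $\int\eta\,G=0$, $|Df|\leq1+|DG|$ and $|G|\leq C$,
\[
\frac d{dt}\int\eta\,|G|^2=2\int\eta\,G\cdot Df\,V\leq C\int\eta\,|V|\,(|G|+|DG|).
\]
Substituting $V=m\dv T+E$, we obtain
\[
H'\leq-c\int\eta^2|\dv T|^2+C\int_{B_1}(|DG|^2+|E|^2).
\]
We integrate from $t_1$ to $0$, and recall that $\|E\|_{L^2(Q_1)}\leq Cr\leq C\epsilon^2$. It follows that $\eta\dv T$ and $\eta V$ have norm at most $C\epsilon$ in $L^2(B_1\times(t_1,0))$.

It remains to bound $\nabla N$. Put $q=\IK^pN$, so that $T=q-\frac1p\IK^pI$. We have
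\[
\frac{d|q|}{ds}\geq\cosh^ps,\qquad \frac d{ds}\frac{\IK^p}p=\tanh s\,\cosh^ps .
\]
Hence $|\nabla(\IK^p/p)|\leq k|\nabla q|$, with $k=\sqrt{1-M^{-2}}<1$. A compactly supported trace-free symmetric tensor $X$ in the plane satisfies $\|\nabla X\|_2=\|\dv X\|_2$. Taking $X=\eta(q-q(F_0))$ gives
\[
(1-k)\|\eta\nabla q\|_2\leq\|\eta\dv T\|_2+C\|DG\|_{L^2(B_1)} .
\]
Finally $|\nabla N|\leq C|\nabla q|$, because $q=(1-|N|^2)^{-p/2}N$ depends diffeomorphically on $N$. Squaring and integrating in time completes the proof.\eop

\subsection{Decay of the excess.}
\begin{lemma}\label{decay}
There are $\theta,\epsilon_0>0$ such that $\mX(r)\leq\epsilon_0$ implies $\mX(\theta r)\leq\frac12\mX(r)$.
\end{lemma}
\pf We shall fix $\theta\leq\frac18$ at the end. If no $\epsilon_0$ works, there are counterexamples $f_j$, rescaled and normalised as above, with excess $\epsilon_j^2\to0$. We may assume that their mean gradients $F_j$ converge to some $F_0$, and that their exponents and the numbers $\varrho(x_0)$ converge. On $Q_{1/2}$ put
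\[
g_j=\frac{f_j-F_jx-c_j}{\epsilon_j},\qquad \lambda_j=\frac{\mu_j-\mu(F_j)}{\epsilon_j},
\]
where the constant $c_j$ gives $g_j$ mean zero.

The gradients $Dg_j$ are bounded in $L^2$. By Lemma \ref{cacc}, $\partial_tg_j=Df_j\,V_j/\epsilon_j$ is bounded in $L^1$. So $g_j$ is bounded in $L^2_tH^1_x$. The same lemma bounds $\lambda_j$ in $L^2_tH^1_x$ and, by (\ref{mu}), bounds $\partial_t\lambda_j$ in $L^1_tH^{-2}_x$.

A sequence bounded in $L^2_tH^1_x$, with time derivatives bounded in $L^1_tH_x^{-2}$, is precompact in $L^2$ \cite[Corollary 4]{Si}. We may thus assume $g_j\to g$ and $\lambda_j\to\lambda$ in $L^2(Q_{1/2})$.

The Beltrami equation for $f_j$ reads
\[
(g_j)_\zbar-\mu_j(g_j)_z=\lambda_j\,(F_jx)_z .
\]
The $\mu_j$ tend to $\mu(F_0)$ boundedly and in measure, so $g$ solves the limiting equation. Subtracting, we see that $(g_j-g)_\zbar-\mu_j(g_j-g)_z\to0$ in $L^2$. By (\ref{Bel}), $Dg_j\to Dg$ strongly in $L^2(Q_{1/4})$.

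Next divide (\ref{resc}) by $\epsilon_j$ and pass to the limit. We use the weak $L^2$ compactness of $V_j/\epsilon_j$, the bound $\|E_j\|_2\le C\epsilon_j^2$, and (\ref{taylor}). The result is
\[
\partial_tg=m_0\,F_0F_0^T\dv\big(W''(F_0)Dg\big),
\]
where $m_0$ is a constant bounded above and below. By Lemma \ref{convex}, $F_0^{-1}g$ solves a symmetric strongly parabolic system with constant coefficients, and these coefficients range over a compact set. Hence the mean square oscillation of $Dg$ on $Q_\theta$ is at most $C_1\theta^2$, with $C_1$ independent of the sequence and of $\theta$.

The excess of $f_j$ at scale $\theta$ is therefore at most $(\theta+C_1\theta^2+o(1))\epsilon_j^2$. This is a contradiction if $\theta+C_1\theta^2<\frac12$.\eop

\subsection{Proof of Proposition \ref{reg}.}
Take a small $\epsilon$, and let $r\geq r_\epsilon$ be given by Lemma \ref{flat}. Normalise so that $|F_r|=1$. At every point of $Q_{r/2}$, the excess at radius $r/2$ is at most $C\epsilon\leq\epsilon_0$. By Lemma \ref{decay}, the excess at each such point decays like a fixed power of the radius.

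The mean gradients therefore converge geometrically and stay within $C\sqrt\epsilon$ of $F_r$. By Campanato's criterion, $Df$ has a bounded parabolic H\"older norm on $Q_{r/4}$, and it is uniformly invertible there. Also $f$ is bounded there after subtracting a constant, as in the proof of Lemma \ref{cacc}.

Now (\ref{local}) exhibits $f$ as a solution of a linear parabolic system with H\"older coefficients. Schauder estimates and differentiation of the equation bound all derivatives of $f$ on $Q_{r/8}$, and so all derivatives of $N$. This proves Proposition \ref{reg} and Theorem \ref{global}.\hfill$\Box$

\section{Fixed exponent; proof of Theorem \ref{fixed}}
\subsection{Bounds uniform in time.}
Let $p>1$ be constant. Then
\[
\tfrac34\min\{1,p-1\}\leq a\leq p+1,
\]
however large $\IK$ is. So (\ref{sub}) holds everywhere for some $\Lambda=\Lambda(p)$. Applying (M) with $\gamma=p/\Lambda$ gives, for $t\geq1$,
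\[
\max\IK^p(\cdot,f_t)\leq C\int_{t-1}^t\mathsf E_p(f_\tau)\,d\tau\leq C\,\mathsf E_p(f_0).
\]
With (\ref{Ulin}) and Proposition \ref{reg}, this bounds $\IK$ for all $t\geq0$ and all derivatives of $N$ for $t\geq1$. The bounds depend on $f_0$ only through an upper bound for $K(f_0)$.

\subsection{The Ahlfors--Hopf differential.}
The metric $g=\sigma(A\,\cdot\,,\cdot)$ has the same area form as $\sigma$, and $f:(R,g)\to S$ is conformal. The tensor $q=\IK^pN$ is trace-free and symmetric for $g$ as well. Up to a constant factor it is the Ahlfors--Hopf differential of $f^{-1}$, pulled back to $R$.

Computed with the connection of $g$, formula (\ref{var}) becomes $\partial_tu=\tr(N\nabla^gX)$. Comparing with (\ref{grad}), we find that
\[
\dv_gq=\sigma(\IK^pV,\cdot)
\]
as one-forms. Let $\phi$ be the orthogonal projection of $q$ onto the differentials holomorphic for $g$. For $t\geq1$ the metrics $g$ lie in a $C^\infty$-compact family, and the kernel of $\dv_g$ has constant dimension. Therefore
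\begin{equation}\label{proj}
\|q-\phi\|_2\leq C\|V\|_2 .
\end{equation}

Let $\tilde f$ be quasiconformal and homotopic to $f$, with distortion tensor $\tilde A=AB$. Then $B$ is $g$-symmetric, with eigenvalues $e^{\pm r}$. Write $B=(\cosh r)I+B^\circ$, so that $|B^\circ|=\sinh r$. We have $\tilde\IK=\IK(\cosh r+\langle N,B^\circ\rangle)$, and convexity gives
\[
\frac{\tilde\IK^p-\IK^p}p\geq\IK^p(1-|N|)(\cosh r-1)+|q|(\cosh r-1)+\langle q,B^\circ\rangle .
\]
Inequality (\ref{RS}) for $f^{-1}\circ\tilde f$ on $(R,g)$ says that
\[
\int_R\big(|\phi|(\cosh r-1)+\langle\phi,B^\circ\rangle\big)\,d\sigma\geq0 .
\]
Combining the two,
\begin{equation}\label{compare}
\frac{\mathsf E_p(\tilde f)-\mathsf E_p(f)}p\geq\int_R\Big(c\,(\cosh r-1)-|q-\phi|\,(e^r-1)\Big)\,d\sigma .
\end{equation}

\subsection{Convergence.}
Take $f=f_t$ and $\tilde f=f_{t'}$, with $t'>t\geq1$. Then $r$ is bounded, so the integrand in (\ref{compare}) is at least $-C|q-\phi|^2$. Let $t'\to\infty$, and use (\ref{proj}) and (\ref{grad}). We obtain
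\[
\mathsf E_p(f_t)-\lim_{t'\to\infty}\mathsf E_p(f_{t'})\leq C\|V\|_2^2\leq-C\frac d{dt}\mathsf E_p(f_t).
\]
Hence $\int_t^\infty\|V\|_2^2\leq Ce^{-ct}$. Interpolating with the bounds on all derivatives of $V$ gives
\[
\int_t^\infty\|V\|_{C^k}\leq C_ke^{-c't}.
\]
By (\ref{transport}), $f_t$ converges exponentially in every $C^k$ to a diffeomorphism $f$, and this limit has $V=0$.

For the limit, $q=\phi$. So (\ref{compare}) shows that $\mathsf E_p(\tilde f)\geq\mathsf E_p(f)$ for every quasiconformal $\tilde f$ in the class. Equality forces $r=0$ almost everywhere, which means that $\tilde f\circ f^{-1}$ is conformal. This proves Theorem \ref{fixed}.

The constants above are uniform when $K(f_0)$ is bounded, so the flow is jointly continuous on $0\leq t\leq\infty$. It fixes the minimisers. Corollary \ref{retract} now follows from (\ref{dil}).\hfill$\Box$

\section{The limit regime; proof of Theorem \ref{main}}
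Now $p=p_0+t$ and $K_*>1$. Put $u_*=\log\cosh\log K_*>0$, so that $U(t)\geq u_*$ for all $t$. Define
\[
\ell(t)=\log\|\IK\|_{L^{p(t)}},\qquad w=e^{p(u-\ell)},\qquad \mD=\int_Rw|V|^2\,d\sigma .
\]
Then $\int w=1$. By (\ref{var}) and (\ref{divT}),
\begin{equation}\label{ell}
\ell'=-\mD+\frac1{p^2}\int_Rw\log w\leq\frac{U-\ell}p ,
\end{equation}
and
\begin{equation}\label{almost}
\dv(wN)=wV+\frac1p\nabla w .
\end{equation}

\subsection{The maximal distortion follows the mean distortion.}
\begin{lemma}\label{sup}
There is $C=C(R,\sigma,K_*)$ such that, for $t\geq1/p_0$ and $P=p(t)$,
\[
U(t)\leq\max\Big\{\frac{u_*}2,\ \max_{[t-1/P,\,t]}\ell\Big\}+\frac CP .
\]
\end{lemma}
\pf On this time interval, $\max\{2,P/2\}\leq p\leq P$. Where $u>u_*/2$, the quantity $\nu$ is bounded below, and so
\[
cP\leq\tfrac12(1+(p-1)\nu)\leq a\leq2P .
\]
Thus (\ref{sub}) holds on that set with $\Lambda=\Lambda_0P$, where $\Lambda_0=\Lambda_0(K_*)$.

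Replace $a$ by $PI$ elsewhere. Then $\omega=\exp(\Lambda\max\{u,u_*/2\})$ satisfies $\partial_t\omega\leq\dv(a\nabla \omega)+CP\omega$ weakly. After rescaling time by the factor $P$, we may apply (M) with $\gamma=1/(2\Lambda_0)$ and with constants independent of $P$. This gives
\[
e^{PU(t)/2}\leq C\Big(e^{Pu_*/4}+\max_{[t-1/P,\,t]}\int_R\IK^{P/2}\Big).
\]
Since $P/2\leq p$, the last integral is at most $e^{P\ell/2}$. Taking logarithms proves the lemma.\eop

Let $\overline\ell(t)=\max\{U(0),\max_{[0,t]}\ell\}$. The lemma, together with (\ref{Ulin}) for $t\leq1/p_0$, gives $U\leq\overline\ell+C/p$ at all times. Whenever $\ell=\overline\ell$, (\ref{ell}) then gives $\ell'\leq C/p^2$. Hence $\overline\ell\leq U(0)+C/p_0$, and
\[
U(t)\leq U(0)+C_0/p_0 .
\]
This is the last assertion of Theorem \ref{main}. From now on, constants may depend on $f_0$ and $p_0$.

In particular $\ell'\leq C/p$. Apply Lemma \ref{sup} at time $t+1$, and recall that $U\geq u_*$. For large $t$ we get
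\begin{equation}\label{lower}
\ell(t)\geq u_*-\frac Cp\geq\frac{u_*}2 .
\end{equation}

\subsection{The rate of convergence.}
Let $\psi_t$ be the $L^2$ projection of $wN$ onto the holomorphic quadratic differentials of $(R,\sigma)$. This is a fixed finite dimensional space of smooth tensors, and $\|wN\|_1\leq1$. So $\psi_t$ is bounded in every norm.

Put $\delta=\|wN-\psi_t\|_2$. The operator $\dv$ is elliptic on trace-free symmetric tensors, and $L^{4/3}\subset H^{-1}$. Therefore (\ref{almost}) gives
\begin{equation}\label{delta}
\delta\leq C\|\dv(wN)\|_{H^{-1}}\leq C\Big(\|w\|_2^{1/2}\,\mD^{1/2}+\frac{\|w\|_2}p\Big).
\end{equation}
On the set $\{w\geq1\}$ we have $u\geq\ell\geq u_*/2$, so $|N|\geq c$ there. Hence $\|w\|_2\leq C(1+\|wN\|_2)\leq C(1+\delta)$. For large $t$, inserting this in (\ref{delta}) and absorbing gives
\[
\|w\|_2\leq C(1+\mD).
\]
By Jensen's inequality, $\int w\log w\leq2\log\|w\|_2\leq C+2\mD$. Thus for large $t$ we have
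\begin{equation}\label{diss}
\ell'\leq-\frac\mD2+\frac C{p^2},
\end{equation}
and also
\begin{equation}\label{delta2}
\delta\leq C\Big(\mD^{1/2}+\frac1p\Big)\quad\mbox{whenever }\mD\leq1 .
\end{equation}

\begin{lemma}\label{gap}
For large $t$ we have $\ell-u_*\leq C(\mD^{1/2}+1/p)$.
\end{lemma}
\pf Since $\ell$ is bounded, we may assume $\mD\leq1$ and $\ell>u_*$. Let $\tilde f$ be any quasiconformal map in the class, and $h=\tilde f^{-1}\circ f_t$. For every unit vector $e$,
\[
\frac{|Dh\,e|^2}{J(z,h)}\leq K(\tilde f)\,Ae\cdot e .
\]
Apply (\ref{RS}) to $h$ and $-\psi_t$, and take the infimum over $\tilde f$. We get
\[
\int_R\Big(\IK\,\big(|\psi_t|-\langle\psi_t,N\rangle\big)-\frac{|\psi_t|}{K_*}\Big)\,d\sigma\geq0 .
\]
Replacing $\psi_t$ by $wN$ changes the integral by at most $C\delta$. Since $\IK(1-|N|)=e^{-s}$, it follows that
\[
\int_Rw\,\beta\,d\sigma\leq C\delta,\qquad \beta=\Big(\frac1{K_*}-e^{-s}\Big)\tanh s .
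\]
Regard $\beta$ as a function of $u$. It is positive for $u>u_*$ and has a simple zero at $u_*>0$. On the bounded range of $u$ we therefore have
\[
\beta\geq c\,(u-u_*)_+-C(u_*-u)_+\geq c\,(\ell-u_*)-C'(\ell-u)_+ .
\]
Finally,
\[
\int_Rw\,(\ell-u)_+=\frac1p\int_Rw\log_+\frac1w\leq\frac1p .
\]
The lemma now follows from (\ref{delta2}).\eop

By Lemma \ref{gap} and (\ref{diss}), the function $y=\ell-u_*$ satisfies $y'\leq-c\,y_+^2+C/p^2$ for large $t$. When $C'$ is large, $C'/p$ is a supersolution of this inequality and dominates $y$ at the starting time. So $\ell\leq u_*+C'/p$. Lemma \ref{sup} then gives $U\leq u_*+C/p$. Equivalently,
\begin{equation}\label{rate}
K_*\leq K(f_t)\leq K_*+\frac Ct .
\end{equation}

\subsection{Convergence of the mappings.}
By (\ref{diss}), $\int^\infty\mD\,dt<\infty$. Choose $t_j\to\infty$ with $\mD(t_j)\to0$. By (\ref{delta2}), after passing to a subsequence, $wN\to\psi$ in $L^2$ and almost everywhere, where $\psi$ is holomorphic.

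The set $\{w\geq\frac12\}$ carries at least half the mass of $w$, and $|N|\geq c$ on it by (\ref{lower}). So $\psi\neq0$. At almost every point, then, $w$ stays bounded away from $0$ along the sequence. There
\[
u=\ell+\frac{\log w}p\geq u_*-o(1),
\]
while $u\leq U\to u_*$. Hence $e^s\to K_*$ and $N/|N|\to\psi/|\psi|$ almost everywhere. In other words
\[
\mu_{f_{t_j}}\to k\frac{\overline\psi}{|\psi|},\qquad k=\frac{K_*-1}{K_*+1}.
\]

Homotopic quasiconformal maps of bounded dilatation form a compact family, modulo translations in genus one. So a subsequence of $f_{t_j}$ converges to a map $f_\infty$ in the class with this Beltrami coefficient. It is a Teichm\"uller mapping, and $K(f_\infty)=K_*$.

It remains to treat all times. Let $e$ be the horizontal direction of $\psi$. In natural coordinates $f_\infty$ is an affine stretch. It carries $e$ and $|\psi|$ to the horizontal direction and area element of a holomorphic differential on $S$. Applying (\ref{RS}) to this differential and to $f_t\circ f_\infty^{-1}$ gives
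\[
K_*\int_R|\psi|\leq\int_R|\psi|\,Ae\cdot e=\int_R|\psi|\,\big(e^s-2\sinh s\,\sin^2\alpha\big),
\]
where $\alpha$ is the angle between $e$ and the direction of greatest stretch of $f_t$. By (\ref{rate}),
\[
\int_R|\psi|\,\big(K(f_t)-e^s+2\sinh s\,\sin^2\alpha\big)\leq\frac Ct .
\]
Pointwise we have
\[
|\mu_{f_t}-\mu_{f_\infty}|^2\leq C\big(|e^s-K_*|+\sinh s\,\sin^2\alpha\big),
\]
and $|e^s-K_*|\leq K(f_t)-e^s+C/t$. This proves the second estimate of Theorem \ref{main}.

In particular $\mu_{f_t}\to\mu_{f_\infty}$ in measure. Every limit of the $f_t$ therefore differs from $f_\infty$ by a conformal automorphism of $S$ homotopic to the identity. Such an automorphism is trivial in genus at least two, and is a translation in genus one. This completes the proof of Theorem \ref{main}.\hfill$\Box$

\subsection{Punctured surfaces.}
The passage to analytically finite hyperbolic surfaces is by branched coverings, as in \cite{Ah}. Represent the homotopy class by a diffeomorphism $f_0$ of the compactified surfaces which is conformal near the punctures. Declare each puncture a cone point of order $7$. By Selberg's lemma, the resulting hyperbolic orbifold has a finite regular covering by a closed surface $\widehat R$. The map $f_0$ lifts to an equivariant diffeomorphism onto the corresponding covering $\widehat S$.

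Run the flow on $\widehat R$ with its hyperbolic metric. By uniqueness the solution stays equivariant, so it descends to an isotopy of quasiconformal diffeomorphisms $R\to S$.

If the lifted class contains a conformal map, we use Theorem \ref{fixed}. Otherwise we use Theorem \ref{main}. In that case $\psi$ is invariant under the covering group, so it descends to an integrable holomorphic differential on $R$. The isotopy converges to the corresponding Teichm\"uller mapping, with the same two estimates. This mapping is extremal, because every competitor lifts to a competitor on $\widehat R$.

\end{document}
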